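\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title{Elliptic curves of stable positive rank in non-abelian extensions of $\Q$}
\author{Claude}
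\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L/\Q$ be a Galois extension not containing $\sqrt{-3}$, which either has degree prime to $3$, or is solvable with cyclic decomposition groups. We construct infinitely many elliptic curves $E/\Q$ with $\rank E(L)=\rank E(\Q)>0$. Every finite solvable group is the Galois group of such a field.
\end{abstract}

\section{Introduction and main results}

An elliptic curve $E$ over a number field $K$ has \emph{stable positive rank} in a finite extension $L/K$ if $\rank E(L)=\rank E(K)>0$.

These curves came to prominence through Hilbert's tenth problem. Poonen \cite{Poonen} showed that such a curve of rank one yields a diophantine definition of $\mathcal{O}_K$ in $\mathcal{O}_L$, and Shlapentokh \cite{Shl} extended this to any positive rank. The \emph{rank stability problem} asks whether every extension $L/K$ admits such a curve. The essential case is that of a Galois extension of $\Q$, since a curve over $\Q$ that gains no rank in the Galois closure of $L$ serves for $L/K$ as well. We solve the problem for two classes of Galois extensions.

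\begin{thm}\label{thm:main}
Let $L/\Q$ be a finite Galois extension with $\sqrt{-3}\notin L$. Assume that either
\begin{enumerate}[(i)]
\item the degree $[L:\Q]$ is prime to $3$, or
\item the group $\Gal(L/\Q)$ is solvable and all decomposition groups are cyclic.
\end{enumerate}
Then there are elliptic curves $E/\Q$, with infinitely many distinct $j$-invariants, such that
\[\rank E(L)=\rank E(\Q)>0.\]
\end{thm}

Case (i) contains all Galois $2$-extensions without $\sqrt{-3}$, however they ramify. Case (ii) contains, for odd $p$, all finite layers of the $p$-class field tower of a quadratic field other than $\Q(\sqrt{-3})$. It also contains fields with any given solvable Galois group $G$. Indeed, Shafarevich's method \cite[Theorem 9.6.7]{NSW} realises $G\times G$ with cyclic decomposition groups, and one of the two resulting $G$-extensions avoids $\sqrt{-3}$. We do not solve the problem for arbitrary $L$; Remark \ref{rem:limits} records where the hypotheses are used.

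Mazur and Rubin \cite{MR10} treated cyclic extensions of prime degree, assuming the finiteness of Tate--Shafarevich groups. Unconditionally, Koymans and Pagano \cite{KP} treated $K(i)/K$ when $K$ has at least $32$ real places, and Zywina \cite{Zywina} treated all quadratic extensions. Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS} had obtained the analogue of the latter result for abelian varieties. These theorems suffice for Hilbert's tenth problem over rings of integers, because diophantine definitions can be composed along a tower. Elliptic curves cannot be composed in this way: a curve for each step does not give a curve for the whole tower. Moreover, for many fields in Theorem \ref{thm:main}, root numbers predict that no curve of rank one can work (Remark \ref{rem:parity}).

As in \cite{KP} and \cite{Zywina}, we specialise a family with a section, and we combine descent with linear patterns of primes. Theorem \ref{thm:main} amounts to excluding all nontrivial irreducible representations of $\Gal(L/\Q)$ from $E(L)\otimes\Q$ at once. In case (ii) we use curves with a point of order $6$, and assign each representation to a descent at $2$ or at $3$ in which it has no trivial constituent. The chosen prime may still divide $[L:\Q]$, and then the outcome of the descent depends on a lattice in the representation. We choose this lattice by a minimality property, in the spirit of Langton's semistable reduction \cite{Langton}. A theorem on spaces of matrices then allows us to remove the Selmer groups by adding auxiliary primes, as is done for quadratic twists in \cite{MR10}.

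The local conditions are imposed by making Tate parameters perfect powers, while the remaining bad primes are values of linear forms. This device was used by Arias-de-Reyna and K\"onig \cite{AK} to control decomposition groups in division fields. We need the refinement of the Green--Tao--Ziegler theorem to Chebotarev classes, due to Frei, K\"onig and Tinkov\'a \cite{FKT}.

Section \ref{sec:tate} reduces the theorem to the vanishing of certain Selmer groups, which depend only on a labelled set of primes. In Section \ref{sec:primes} we choose the lattices and the primes. In Section \ref{sec:curves} we find elliptic curves with these bad primes and with a point of infinite order.

\section{Descent and Tate curves}\label{sec:tate}

Fix $L$ as in Theorem \ref{thm:main}, and one of the two cases that applies to it. Put $G=\Gal(L/\Q)$, $L'=L(\zeta_3)$ and $\Gamma=\Gal(L'/\Q)=G\times\Z/2\Z$. Let $N=3$ in case (i) and $N=6$ in case (ii). The letter $\ell$ always denotes a prime divisor of $N$.

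For each place $v$ we fix an embedding $\overline\Q\to\overline\Q_v$. It determines a place $w$ of $L$ and a decomposition group $D_v\subset G$. Whenever a prime is produced by Chebotarev's theorem, we choose the embedding so that its Frobenius is the prescribed element.

Let $V_0$ be a nontrivial irreducible $\Q[G]$-module. For some $\ell$, the image of $G$ in $\mathrm{GL}(V_0)$ has a nontrivial normal subgroup $Z$ of order prime to $\ell$. In case (i) we take the whole image. In case (ii) we take a minimal normal subgroup, whose order is a prime power. Fix such $\ell$ and $Z$, and put $V=V_0\otimes\Q_\ell$. Then $V$ is self-dual and $V^Z=0$. We have $\rank E(L)=\rank E(\Q)$ as soon as
\begin{equation}\label{eq:goal}
(E(L)\otimes V)^G=0
\end{equation}
holds for each of these finitely many $V$.

\subsection{Two local conditions}

All lattices in $V$ are assumed $G$-stable. A \emph{layer} is a quotient $X=M/M'$, together with the lattices $\ell M\subset M'\subsetneq M$ defining it. Its dual $X^\vee=M'^\vee/M^\vee$ is again a layer, and we put $X^*=X^\vee(1)$. Since $V^Z=0$ and $\ell\nmid|Z|$, neither $X$ nor $X^*$ has a trivial composition factor as a $\Gamma$-module.

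For $g\in G$ we have $V=V^g\oplus W_g$, where $W_g=(g-1)V$. We define
\[S_g=\im(M^g\to X),\qquad K_g=\im(M\cap W_g\to X),\qquad \pi_g\colon X\to Q_g=X/K_g.\]
For a place $v$, put $h^0_v=\dim H^0(\Q_v,X)$ and
\begin{align*}
\cA_v(X)&=\im\big(H^1(\Q_v,M)_{\rm tors}\to H^1(\Q_v,X)\big),\\
\cB_v(X)&=\im\big(H^1(\Q_v,M(1))\to H^1(\Q_v,X(1))\big).
\end{align*}
If $p\nmid 6\disc L$, let $\iota_p$ be an element of the inertia group at $p$ that generates tame inertia. The \emph{residue} of a class $c$ is $\res_p c=c(\iota_p)$. If $p\equiv1\pmod 3$, we identify $X(1)$ with $X$ over $\Q_p$.

\begin{lem}\label{lem:local}
\begin{enumerate}[(1)]
\item The groups $\cB_v(X)$ and $\cA_v(X^\vee)$ are exact annihilators under local duality.
\item If $D_v=\langle g\rangle$, then $\cA_v(X)$ consists of the classes of cocycles $c$ of $D_v$ with $c(g)\in K_g$. Its dimension is $h^0_v-\dim Q_g$.
\item If $p\equiv 1\pmod 3$ is unramified in $L$ with Frobenius $g$, then $\cB_p(X)$ consists of the classes with residue in $S_g$. Its dimension is $h^0_p+\dim S_g$.
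\item If $\ell\nmid|D_v|$, then $\cA_v(X)=0$ and $\cB_v(X)=H^1(\Q_v,X(1))$.
\end{enumerate}
\end{lem}

\begin{proof}
The annihilator of $\cB_v(X)$ is the kernel of $H^1(\Q_v,X^\vee)\to H^1(\Q_v,V^\vee/M^\vee)$. This kernel is the image of $H^0(\Q_v,V^\vee/M'^\vee)$, and the latter group maps onto $H^1(\Q_v,M'^\vee)_{\rm tors}$. This proves (1).

Since $H^1(L_w,M)$ is torsion-free, we have $H^1(\Q_v,M)_{\rm tors}=H^1(D_v,M)$. With (1), this gives (4). The values at $g$ of the cocycles $\langle g\rangle\to M$ form the group $M\cap W_g$. Hence $\cA_v(X)\cong K_g/(g-1)X$, which is (2).

In (3), the unramified classes of $M(1)$ map onto those of $X(1)$, and the residue maps $H^1(\Q_p,M(1))$ onto $M^g$.
\end{proof}

\subsection{Configurations}

A \emph{configuration} is a finite set of places, each labelled \emph{\'etale} or \emph{toric}, subject to the following rules. The real place is \'etale. In case (i), no prime dividing $6\disc L$ is labelled. In case (ii), all primes dividing $6\disc L$ are \'etale, and all toric primes are $1$ modulo $3$. At primes that split completely in $L'$, the label may depend on $\ell$. In both cases $D_v$ is cyclic at every labelled place.

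A configuration defines local conditions on each layer $X$:
\[\cL_v(X)=\begin{cases}
\cA_v(X)&\text{if $v$ is \'etale},\\
\cB_v(X)&\text{if $v$ is toric and $v\equiv1\pmod 3$},\\
H^1(\Q_v,X)&\text{if $v$ is toric and $v\equiv2\pmod 3$},\\
H^1_{\rm ur}(\Q_v,X)&\text{if $v$ is unlabelled}.
\end{cases}\]
Let $H(X)\subset H^1(\Q,X)$ be the resulting Selmer group, and let $H^*(X)\subset H^1(\Q,X^*)$ be the dual Selmer group, defined by the conditions $\cL_v(X)^\perp$.

Now let $E/\Q$ have a rational point of order $N$, and let $E\to E_\ell$ be the quotient by its multiple of order $\ell$. Let $v$ be the real place or a prime of multiplicative reduction. Then $E$ and $E_\ell$ are Tate curves over $\Q_v$, up to an unramified quadratic twist if the reduction is non-split \cite[Chapter V]{Silverman}. Call their parameters $q$ and $q_\ell$. There are two possibilities.
\begin{itemize}
\item The kernel is $\mu_\ell\subset\mathbb{G}_m$, and $q_\ell=q^\ell$. We say that $E$ has \emph{toric type} and put $u=q$.
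\item The kernel is not $\mu_\ell$, and $q=q_\ell^\ell$. We say that $E$ has \emph{\'etale type} and put $u=q_\ell$.
\end{itemize}
We say that $E$ \emph{realises the configuration to depth $k$} if the following hold for every $\ell$.
\begin{enumerate}[(a)]
\item The curve has good reduction at the unlabelled primes. In case (i), its point of order $3$ has nonzero reduction modulo $3$.
\item The curve has multiplicative reduction at the labelled primes, split in case (ii). At every labelled place its type is the label.
\item At every labelled place $v$ with $\ell\mid |D_v|$, the parameter $u$ is an $\ell^k$-th power in $\Q_v$.
\end{enumerate}

\begin{prop}\label{prop:descent}
Let $M=M_0\supsetneq\dots\supsetneq M_r=\ell M$ be lattices in $V$, and put $X_j=M_j/M_{j+1}$. Suppose that a configuration satisfies $H(X_j)=H^*(X_j^\vee)=0$ for all $j$. Then there is an integer $k$ such that \eqref{eq:goal} holds for every curve $E$ realising the configuration to depth $k$. This integer depends only on the lattices and on the labelled places with $D_v\ne1$.
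\end{prop}

\begin{proof}
As $k$ grows, the images of the finite groups $H^1(\Q_v,(M_j/\ell^kM_j)(1))$ in $H^1(\Q_v,X_j(1))$ decrease to $\cB_v(X_j)$. Choose $k$ so that equality holds for all $j$ and all labelled $v$ with $D_v\neq1$.

In the rational Tate module $V_\ell E$, put $T_0=T_\ell E$, $T_1=T_\ell E_\ell$ and $T_{i+2}=\ell^{-1}T_i$ for $i\in\Z$. Then $T_1/T_0=\Z/\ell\Z$ and $T_2/T_1=\mu_\ell$. The lattices
\[\cT_{i,j}=T_i\otimes M+T_{i+1}\otimes M_j\]
form a chain in $V_\ell E\otimes V$. The quotient $\cT_{i,j}/\cT_{i,j+1}$ is $X_j$ for even $i$ and $X_j(1)$ for odd $i$.

Suppose that \eqref{eq:goal} fails. The Kummer map gives a nonzero class $c\in H^1(\Q,V_\ell E\otimes V)$, unramified outside a finite set. We take cohomology with ramification restricted to this set. The quotients in our chain have no Galois invariants, so the groups $H^1(\cT_{i,j})$ form a chain of lattices in $H^1(V_\ell E\otimes V)$. Choose $i,j$ such that $c$ lies in $H^1(\cT_{i,j})$ but not in $H^1(\cT_{i,j+1})$, and write $\cT=\cT_{i,j}$. The image $\bar c$ of $c$ in $H^1(\Q,\cT/\cT_{i,j+1})$ is nonzero. We obtain a contradiction by showing that $\bar c\in H(X_j)$ if $i$ is even, and $\bar c\in H^*(X_j^\vee)$ if $i$ is odd.

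\emph{Unlabelled primes $v\ne\ell$.} The inertia group $I_v$ acts on $\cT$ through a group of order prime to $\ell$, so $H^1(I_v,\cT)=\cT^{I_v}(-1)$. By the Weil bounds this group has no Frobenius invariants. Hence $\bar c$ is unramified.

\emph{The prime $v=\ell$, if unlabelled.} Here we are in case (i) and $v=3$. Over $L_w$, a basis of $M$ adapted to the $M_j$ writes $\cT$ as a direct sum of Tate modules of $E$ and $E_3$. The cokernel of the Kummer map into the $H^1$ of a Tate module is torsion-free, so the components of $c$ are Kummer classes. By (a), the kernel of $E\to E_3$ extends to the \'etale group scheme $\Z/3\Z$, and the kernel of the dual isogeny extends to $\mu_3$. So over $L_w$ the class $\bar c$ is unramified if $i$ is even. If $i$ is odd it comes from units, and is thus orthogonal to all unramified classes. Both properties descend to $\Q_3$, since $3\nmid[L_w:\Q_3]$.

\emph{Labelled places.} Suppose first that $E$ is a Tate curve over $\Q_v$. The Tate module of $\mathbb{G}_m/u^\Z$ has a basis $\varepsilon,\eta$, given by roots of unity and by roots of $u$. Up to a common scalar, the pair $T_i\subset T_{i+1}$ has one of two shapes.

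The first is $\langle\varepsilon,\ell\eta\rangle\subset\langle\varepsilon,\eta\rangle$. It occurs for even $i$ at \'etale places and for odd $i$ at toric places. Then $\cT=\varepsilon\otimes M\oplus\eta\otimes M_j$, and the map to $\cT/\cT_{i,j+1}$ factors through the quotient $M_j$. Kummer classes of a Tate curve come from $\Z_\ell(1)=\langle\varepsilon\rangle$, so the image of $c$ in $H^1(\Q_v,M_j)$ is torsion. Thus $\bar c\in\cA_v(X_j)$.

The second is $\langle\ell\varepsilon,\ell\eta\rangle\subset\langle\varepsilon,\ell\eta\rangle$, and then $\cT=\varepsilon\otimes M_j\oplus\eta\otimes\ell M$. We claim that $\bar c\in\cB_v(X_j)$. By Lemma \ref{lem:local}(4) we may assume that $\ell\mid|D_v|$. By (c), we can then choose $\eta$ Galois-invariant modulo $\ell^k\varepsilon$. The projection $\cT\to(M_j/\ell^kM_j)(1)$ is therefore equivariant, and the claim follows from the choice of $k$.

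By Lemma \ref{lem:local}(1), these are the required conditions. Non-split reduction occurs only in case (i), where $\cL_v$ is zero at \'etale places and everything at toric places. The argument for the first shape still gives $\bar c=0$ at $v$, since the Galois group acts on the quadratic twist of $M_j$ through a group of order prime to $3$. For the second shape there is nothing to prove.
\end{proof}

\section{A choice of lattices and primes}\label{sec:primes}

This section involves no elliptic curves. We fix the lattices to be used in Proposition \ref{prop:descent}, and show that any configuration can be enlarged until its Selmer groups vanish.

\subsection{Stable layers}

For a lattice $M$, let $\gamma_g(M)$ be the length of $M/(M^g\oplus(M\cap W_g))$. This quotient is killed by $|G|$, so $\gamma_g$ is bounded. If $e$ is the projector onto $V^g$, the quotient has the same length as $(eM\oplus(1-e)M)/M$. It follows that $\gamma_g(M^\vee)=\gamma_g(M)$.

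Choose weights $w_g$, for $g\in G$, which are distinct powers of one large integer. Then, for each of our $V$, the number $\sum_g w_g\gamma_g(M)$ determines all the $\gamma_g(M)$. Call $M$ \emph{optimal} if it minimises this number among the lattices in $V$.

In each $V$, fix an optimal lattice $M$ and a maximal chain of optimal lattices between $M$ and $\ell M$. Let $\cX$ be the finite set consisting of the layers of all these chains and their duals. Each $X\in\cX$ is a quotient of two optimal lattices with no optimal lattice strictly between them.

\begin{lem}\label{lem:stable}
Let $X\in\cX$. Then $\dim S_g=\dim Q_g$ for all $g$. For every $G$-submodule $0\ne Y\subsetneq X$,
\[\sum_g w_g\dim\pi_g(Y)>\sum_g w_g\dim(Y\cap S_g).\]
\end{lem}

\begin{proof}
Write $X=M/M'$, and let $Y=M''/M'$ be any submodule. The images of $M''^g$ and $M''\cap W_g$ in $X$ are $Y\cap S_g$ and $Y\cap K_g$. Hence
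\[\gamma_g(M'')-\gamma_g(M')=\dim Y-\dim(Y\cap S_g)-\dim(Y\cap K_g)=\dim\pi_g(Y)-\dim(Y\cap S_g).\]
For $Y=X$ the left side is zero. For $0\neq Y\neq X$ the lattice $M''$ is not optimal.
\end{proof}

We write $d_g=d_g(X)$ for the common dimension of $S_g$ and $Q_g$. We will use the following theorem from the invariant theory of quivers \cite{King,DW}; see \cite{IQS} for this formulation.

\begin{thm}\label{thm:blowup}
Let $\Omega$ be an algebraically closed field and $\mathcal{M}\subset \mathrm{Mat}_n(\Omega)$ a linear subspace. Suppose that $\dim\mathcal{M}U\ge\dim U$ for every subspace $U\subset \Omega^n$. Then $\mathcal{M}\otimes \mathrm{Mat}_d(\Omega)$ contains an invertible matrix for some $d\geq1$.
\end{thm}

If $\Omega=\overline\F_\ell$ and $\mathcal{M}$ is defined over $\F_\ell$, it is enough to test subspaces defined over $\F_\ell$. Indeed, the function $\dim U-\dim\mathcal{M}U$ is supermodular, so it has a unique largest maximiser.

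A \emph{frame} is a tuple $(g_1,\dots,g_m)$ in $G$ with a matrix $B\in \mathrm{Mat}_m(\Z[G])$ such that, for every $X\in\cX$, the map
\[\pi B\colon\ \bigoplus_j S_{g_j}\longrightarrow\bigoplus_j Q_{g_j},\qquad \pi=\bigoplus_j\pi_{g_j},\]
is bijective.

\begin{lem}\label{lem:frame}
For some $d\ge1$ there is a frame in which every $g\in G$ occurs $dw_g$ times.
\end{lem}

\begin{proof}
Fix $X$, and let $\mathcal{M}$ be the space of maps $\bigoplus S_g^{w_g}\to\bigoplus Q_g^{w_g}$ induced by matrices over $\F_\ell[G]$. Given a subspace $U$ of the source, let $Y\subset X$ be the submodule generated by the coordinates of its elements. Then $U\subset\bigoplus(Y\cap S_g)^{w_g}$ and $\mathcal{M}U=\bigoplus\pi_g(Y)^{w_g}$. By Lemma \ref{lem:stable}, Theorem \ref{thm:blowup} applies.

Taking direct sums, we may use the same $d$ for all $X$. A general matrix over $\overline\F_\ell[G]$ then works for all $X$ of characteristic $\ell$ at once. Its coefficients lie in some $\F_{\ell^e}$, and an embedding $\F_{\ell^e}\subset \mathrm{Mat}_e(\F_\ell)$ turns it into a matrix over $\F_\ell[G]$, with $d$ replaced by $de$. In case (ii), take direct sums again to match the sizes for $\ell=2$ and $\ell=3$. Finally lift to $\Z[G]$ by the Chinese remainder theorem.
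\end{proof}

A frame defines an endomorphism $P_B=(\pi B)^{-1}\pi$ of each $X^m$, with image $\bigoplus S_{g_j}$ and kernel $\bigoplus K_{g_j}$. Let $\Lambda\subset\prod_{X\in\cX}\End(X)$ be the set of all operators $aP_Bb$, where $B$ belongs to a frame, and $a$ and $b$ are a row and a column with entries in $\Z[G]$.

The frame with $m=1$, $g_1=1$ and $B=1$ shows that $\Lambda$ contains the image of $\Z[G]$. Direct sums of frames show that $\Lambda$ is closed under addition. The product $aP_Bb\cdot a'P_{B'}b'$ is obtained from the row $(a,0)$, the matrix $\left(\begin{smallmatrix}B&-ba'\\0&B'\end{smallmatrix}\right)$ and the column $(0,b')$. So $\Lambda$ is a finite ring.

\begin{lem}\label{lem:simple}
Every $X\in\cX$ is a simple $\Lambda$-module. Homomorphisms of $\Lambda$-modules between members of $\cX$ respect the subspaces $S_g$ and $K_g$.
\end{lem}

\begin{proof}
Take the frame of Lemma \ref{lem:frame}. The entries of $P_B$ lie in $\Lambda$, so homomorphisms respect its image and its kernel. If $Y\subset X$ is a $\Lambda$-submodule, then $(\pi B)^{-1}$ maps $\bigoplus\pi_{g_j}(Y)$ injectively into $\bigoplus(Y\cap S_{g_j})$. By Lemma \ref{lem:stable}, $Y$ is $0$ or $X$.
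\end{proof}

By Lemmas \ref{lem:local} and \ref{lem:simple}, the finite field $\F_X=\End_\Lambda(X)$ acts on $H(X)$, and $\Lambda$-isomorphic layers have isomorphic Selmer groups in every configuration. Let $\cX_0\subset\cX$ be a set of representatives for the isomorphism classes. By Wedderburn's theorem,
\begin{equation}\label{eq:density}
\Lambda\longrightarrow\prod_{X\in\cX_0}\End_{\F_X}(X)\quad\text{is surjective.}
\end{equation}

\subsection{Removing the Selmer groups}

Call a configuration \emph{balanced} if $\sum_v(\dim\cL_v(X)-h^0_v)=0$ for all $X\in\cX$. Since $X$ and $X^*$ have no Galois invariants, the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} then gives
\begin{equation}\label{eq:GW}
\dim H(X)=\dim H^*(X).
\end{equation}
We also use Poitou--Tate duality in the following form \cite[Theorem 2.3.4]{MR04}. Add a toric prime $p\equiv1\pmod3$ with Frobenius $g$, and let $H_p(X)$ be the new Selmer group. Then $\res_p\colon H_p(X)\to S_g$ has kernel $H(X)$. Its image is the annihilator in $S_g$ of the elements $c^*(\Frob_p)$, for $c^*\in H^*(X)$.

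\begin{prop}\label{prop:kill}
Every configuration can be enlarged to a balanced one with $H(X)=H^*(X)=0$ for all $X\in\cX$. The new primes can be taken outside any given finite set, congruent to $1$ modulo $3$, and with labels independent of $\ell$.
\end{prop}

\begin{proof}
\emph{Step 1: balancing.} An \'etale place with $D_v=\langle g\rangle$ contributes $-d_g$ to the sum. A toric prime with Frobenius $g$ contributes $d_g$ if it is $1$ modulo $3$. If it is $2$ modulo $3$, we are in case (i), and it contributes $\dim H^2(\Q_v,X)=d_{g^2}-d_g$. There are primes with Frobenius $(g,1)\in\Gamma$ for every $g$, so we can balance the configuration. We arrange also that it contains, for every $g$, an \'etale prime and a toric prime with Frobenius $(g,1)$. We call these the \emph{reference primes} for $g$.

Restriction to $G_{L'}$ is now injective on $H(X)$ and on $H^*(X)$. To see this, let $G_0\subset G\times 1$ be the kernel of the action on $V$. The normal subgroup $Z$ of $\Gamma/G_0$ has order prime to $\ell$ and no fixed vectors, so $H^1(\Gamma/G_0,X)=H^1(\Gamma/G_0,X^*)=0$. A class inflated from $\Gamma$ is therefore determined by its values on $G_0$. For $g\in G_0$ we have $K_g=0$ and $S_g=X$. So classes in $H(X)$ are trivial at the \'etale reference prime for $g$, and classes in $H^*(X)$ are trivial at the toric one. This proves injectivity.

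Suppose that $H(X_1)\neq0$ for some $X_1\in\cX_0$. We will find a balanced enlargement in which $\dim H(X_1)$ drops and no $\dim H(X)$ grows. The proposition then follows by induction and \eqref{eq:GW}.

\emph{Step 2: one toric prime.} By \eqref{eq:GW} and Step 1, there are $\tau,\tau'\in G_{L'}$ such that evaluation at $\tau$ is nonzero on $H(X_1)$, and evaluation at $\tau'$ is nonzero on $H^*(X_1)$. Let $F_1$ be the Galois extension of $\Q$ cut out over $L'$ by all the groups $H^*(X)$. Add a toric prime $p_0$ with Frobenius $\tau'$ in $F_1$. Put $R_X=\res_{p_0}H_{p_0}(X)\subset X$. By Poitou--Tate duality, $R_{X_1}\ne X_1$.

For $\lambda\in\Lambda$ consider the $\F_X$-linear map
\begin{equation}\label{eq:map}
H_{p_0}(X)\to X,\qquad c\mapsto c(\tau)+\lambda\res_{p_0}c.
\end{equation}
Choose $\F_X$-linear splittings $H_{p_0}(X)=H(X)\oplus R_X$. By \eqref{eq:density}, we can choose $\lambda$ so as to prescribe the restriction of \eqref{eq:map} to $R_X$, for all $X\in\cX_0$ at once. Make all these restrictions injective. For $X_1$, require in addition that the image of $R_{X_1}$ omit one nonzero value $c(\tau)$ with $c\in H(X_1)$. Then the kernel of \eqref{eq:map} has dimension at most $\dim H(X)$, with strict inequality for $X_1$. It remains to realise these kernels as Selmer groups.

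\emph{Step 3: more toric primes.} Write $\lambda=aP_Bb$ for a frame $(g_1,\dots,g_m)$, $B$. Let $p$ be a new prime with the same Frobenius in $F_1$ as the toric reference prime for $g_j$. By Poitou--Tate duality, $\res_p\colon H_p(X)\to S_{g_j}$ is surjective for all $X$. The subspaces
\[\{(\res_pc,\,c(\tau)):c\in H_p(X)\}\subset S_{g_j}\times X\]
can take only finitely many values. So we can find two such primes $p_j,p_j'$ for which these subspaces agree for all $X$. There are then linear sections $c_j\colon S_{g_j}\to H_{p_j}(X)$ and $c'_j\colon S_{g_j}\to H_{p'_j}(X)$ of the residue maps such that $c_j(s)(\tau)=c_j'(s)(\tau)$ for all $s$.

Choose all these primes distinct. Let $\widetilde H(X)$ be the Selmer group obtained by adding $p_0$ and all $p_j,p'_j$ as toric primes. For $c\in\widetilde H(X)$ write $s_0=\res_{p_0}c$, $s=(\res_{p_j}c)_j$ and $s'=(\res_{p'_j}c)_j$. Consider the conditions
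\begin{equation}\label{eq:conditions}
\pi B(s+s')=0,\qquad \pi(Bs-bs_0)=0,\qquad c(\tau)+as=0.
\end{equation}
The first two say that $s=-s'=P_Bbs_0$. The map $c\mapsto c-\sum_j(c_j(s_j)-c_j'(s_j))$ is an isomorphism from the subgroup they define onto $H_{p_0}(X)$. It preserves $s_0$ and $c(\tau)$. So the subgroup defined by all of \eqref{eq:conditions} is isomorphic to the kernel of \eqref{eq:map}.

\emph{Step 4: \'etale primes.} We have $c(h\iota_ph^{-1})=h\res_pc$ for $h\in G_\Q$. Hence any $\Z[G]$-linear combination of the residues $s_0,s_j,s'_j$ equals $c(\theta)$, for some $\theta\in G_{L'}$ independent of $X$ and $c$. So \eqref{eq:conditions} consists of $2m+1$ conditions of the form $\pi_g(c(\theta))=0$ with $\theta\in G_{L'}$. The element $g$ equals each $g_j$ twice, and equals $1$ in the last condition.

Let $F_2$ be cut out over $L'$ by all the $\widetilde H(X)$, and let $\sigma_g$ be a Frobenius at the \'etale reference prime for $g$. For a cocycle $c$ with class in $\widetilde H(X)$, we have $c(\sigma_g)\in K_g$ and $c(\theta\sigma_g)=c(\theta)+c(\sigma_g)$. So a new \'etale prime with Frobenius $\theta\sigma_g$ in $F_2$ imposes exactly the condition $\pi_g(c(\theta))=0$. Adding $2m+1$ such primes gives a balanced configuration whose Selmer groups are defined by \eqref{eq:conditions}.
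\end{proof}

\subsection{Room for further primes}

Our curves will have a few large bad primes that must be chosen simultaneously, with no control on how they interact. We pair each of them with an auxiliary prime so that this interaction does not matter.

\begin{prop}\label{prop:room}
Consider a balanced configuration with $H(X)=H^*(X)=0$ for all $X\in\cX$, and let $r,f\ge1$. There exist
\begin{itemize}
\item arbitrarily large distinct primes $p_1,\dots,p_r$ that split completely in $L'(\zeta_f)$,
\item a finite Galois extension $F/\Q$ containing $L'$, with the same maximal abelian subfield as $L'$,
\item elements $\sigma_1,\dots,\sigma_r\in\Gal(F/L')$,
\end{itemize}
with the following property. Let $q_1,\dots,q_r$ be further distinct primes with Frobenius $\sigma_1,\dots,\sigma_r$ in $F$. Add all $p_i$ and $q_i$ to the configuration, in any way such that $p_i$ and $q_i$ have opposite labels for every $\ell$. Then all $H(X)$ and $H^*(X)$ remain zero.
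\end{prop}

\begin{proof}
For a new prime $p$ split in $L'$, let $H_p(X)$ and $H_p^*(X)$ be obtained from $H(X)$ and $H^*(X)$ by dropping the condition at $p$. By Poitou--Tate duality, $\res_p$ maps them isomorphically onto $X$ and $X^*$. Let $F_p$ be the field cut out over $L'$ by these groups, for all $X$.

Choose the $p_i$ successively, with $p_i$ split completely in $L'(\zeta_f)$ and in $F_{p_j}$ for $j<i$. Then the classes in $H_{p_j}(X)$ and $H^*_{p_j}(X)$ are trivial at $p_i$ for $j<i$. Pairing them with $H^*_{p_i}(X)$ and $H_{p_i}(X)$, the reciprocity law shows that the latter classes are trivial at $p_j$ as well.

Let $F$ be the compositum of the $F_{p_i}$, and let $\sigma_i$ be the image of $\iota_{p_i}$. The $\Gamma$-module $\Gal(F/L')$ embeds in a product of modules $X$ and $X^*$. It therefore has no trivial quotient, and lies in the commutator subgroup of $\Gal(F/\Q)$.

Let $c$ lie in the Selmer group of $X$ for the enlarged configuration. Suppose that $q_i$ is toric, and pair $c$ with $c^*\in H^*_{p_i}(X)$. The local pairings vanish at the old places. They vanish at the new \'etale primes, including $p_i$, because $c$ is trivial there. They vanish at the toric $p_j$, and at the toric $q_j$ with $j\neq i$, because $c^*$ is trivial there. By reciprocity, $\res_{q_i}c$ is orthogonal to $c^*(\Frob_{q_i})=\res_{p_i}c^*$, which is an arbitrary element of $X^*$. So $c$ is unramified at all the $q_i$.

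It follows that $c$ lies in the sum of the groups $H_{p_j}(X)$ with $p_j$ toric. For such $j$ the prime $q_j$ is \'etale, so $\res_{p_j}c=c(\Frob_{q_j})=0$. Thus $c=0$. The enlarged configuration is balanced, and \eqref{eq:GW} finishes the proof.
\end{proof}

\section{Construction of the elliptic curves}\label{sec:curves}

We first write down, in each case, a family of curves whose discriminant is a product of linear forms. We then impose congruences at the primes of a configuration. Finally, we make the remaining factor of each linear form a prime with prescribed Frobenius.

\subsection{Two families}

For $\xi,\eta,\zeta\in\Q^\times$, consider the curve
\begin{equation}\label{eq:curve}
E\colon\ y^2+axy+by=x^3,\qquad a=\xi+\eta+\zeta,\quad b=\xi\eta\zeta.
\end{equation}
Its invariants are $\Delta=b^3(a^3-27b)$ and $c_4=a(a^3-24b)$. The point $(0,0)$ has order $3$, and the quotient $E_3$ has invariants $b(a^3-27b)^3$ and $a(a^3+216b)$. Suppose that $a,b$ are $p$-integral and $p\nmid 3a$. Then, for $\ell=3$, the reduction is multiplicative of \'etale type if $p\mid b$, and of toric type if $p\mid a^3-27b$.

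\begin{lem}\label{lem:rank}
Suppose that $\Delta\neq0$, and that there are two primes at which $(\xi,\eta,\zeta)$ has valuations $(1,0,0)$ and $(0,1,0)$ respectively. Then $\rank E(\Q)>0$.
\end{lem}

\begin{proof}
The function $y$ induces the descent homomorphism $E(\Q)\to\Q^\times/\Q^{\times3}$. The points $(0,-b)$ and $(-\xi\eta,\xi^2\eta)$ of $E$ map to $\xi\eta\zeta$ and $\xi^2\eta$, which are independent modulo cubes. So $E(\Q)/3E(\Q)$ has dimension at least $2$, whereas $E(\Q)[3]$ is cyclic.
\end{proof}

\paragraph{Case (i).}
Let $m=18\,|\disc L|$. Choose an integer $\alpha$, prime to $m^3-1$, such that $\alpha^3+27$ is prime to $m$. This is possible by the Chinese remainder theorem, since $\alpha^3+27$ takes the coprime values $19$ and $-37$. Note that $3\nmid\alpha$. Put $\xi_0=1+m\alpha-m^3$ and
\[(\xi,\eta,\zeta)=(s+\xi_0t,\ s-t,\ s+m^3t).\]
At $(s,t)=(0,1)$ we get a curve $E^0$ isomorphic to $y^2+\alpha xy-\xi_0y=x^3$. Its discriminant $-\xi_0^3(\alpha^3+27\xi_0)$ is prime to $m$. It is semistable, because $\gcd(\alpha,\xi_0)=1$.

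Expanding gives $a^3-27b=t^2\psi$ with $\psi$ linear. The coefficient of $s$ in $\psi$ is $\frac92$ times the sum of the squared differences of $\xi_0,-1,m^3$. These three numbers are distinct modulo $3$, so this coefficient is nonzero. The form $a=3s+m\alpha t$ is proportional to none of $\xi,\eta,\zeta$. It follows that the six forms $\xi,\eta,\zeta,t,\psi,a$ are pairwise independent.

Let $\psi_1,\dots,\psi_5$ be the forms $\xi,\eta,\zeta,t,\psi$, scaled so that $\psi_i(0,1)=1$. We call the first three \'etale and the last two toric.

\paragraph{Case (ii).}
We use the cubics $(x_1+x_2+x_3)(x_1^{-1}+x_2^{-1}+x_3^{-1})=n$ studied in \cite{BGN}. Put $z=13s$, $(x_1,x_2,x_3)=(z+5t,z+8t,z)$ and
\[(\xi,\eta,\zeta)=\Big(\frac{x_2+x_3}{x_1},\frac{x_3+x_1}{x_2},\frac{x_1+x_2}{x_3}\Big).\]
Then $a=n-3$ and $b=n-1$, where
\begin{align*}
n\,x_1x_2x_3&=(3z+13t)(z+2t)(3z+20t),\\
(n-1)\,x_1x_2x_3&=2(z+4t)(2z+5t)(2z+13t),\\
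(n-9)\,x_1x_2x_3&=2t^2(49z+260t).
\end{align*}
The point $(-1,-1)$ has order $2$. Moving it to the origin and completing the square gives the model
\begin{equation}\label{eq:two}
y^2=x\big(x^2+\tfrac14(n^2-6n-3)x+n\big).
\end{equation}
The discriminants of $E$, $E_2$ and $E_3$ are
\[n^2(n-1)^3(n-9),\qquad n(n-1)^6(n-9)^2,\qquad n^6(n-1)(n-9)^3.\]
Their $c_4$-invariants are monic quartics in $n$, whose values at $n=0,1,9$ are units in $\Z[1/6]$. Comparing the poles of the three $j$-invariants gives the following types.
\begin{center}
\begin{tabular}{c|l|c|c|c}
$n$&forms&pole orders for $E,E_2,E_3$&$\ell=2$&$\ell=3$\\\hline
$\infty$&$z,\ z+5t,\ z+8t$&$6,3,2$&\'etale&\'etale\\
$1$&$z+4t,\ 2z+5t,\ 2z+13t$&$3,6,1$&toric&\'etale\\
$0$&$3z+13t,\ z+2t,\ 3z+20t$&$2,1,6$&\'etale&toric\\
$9$&$t,\ 49z+260t$&$1,2,3$&toric&toric
\end{tabular}
\end{center}
These eleven forms are pairwise independent. Call them $\psi_1,\dots,\psi_{11}$, scaled so that $\psi_1=s$ and $\psi_i(0,1)=1$ for $i>1$.

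\medskip
In either case, let $r$ be the number of forms. For each $i$ we can choose an index $i^*$ such that $\psi_i$ and $\psi_{i^*}$ have opposite types for every $\ell$.

\subsection{Conditions at the auxiliary primes}\label{sec:congruences}

Choose $f$ such that the maximal abelian subfield of $L'$ lies in $\Q(\zeta_f)$. Let $S$ be a finite set of primes containing the primes up to $13$ and those dividing $f\disc L$. We take $S$ so large that the following hold for all $p\notin S$. The $\psi_i$ have $p$-integral coefficients and are pairwise independent modulo $p$. For integers $(s,t)\not\equiv(0,0)\pmod p$, the curve $E$ has good reduction at $p$ unless $p$ divides some $\psi_i(s,t)$. In that event the reduction is multiplicative, of the type of $\psi_i$.

We start from the following configuration. In case (i), label $\infty$ \'etale and label the bad primes of $E^0$, which lie in $S$, by their types. In case (ii), label $\infty$ and all primes in $S$ \'etale. Apply Proposition \ref{prop:kill}, and let $S'$ be the set of added primes, taken disjoint from $S$. Let $k$ be a depth as in Proposition \ref{prop:descent}, valid for all our $V$.

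Next apply Proposition \ref{prop:room} to obtain $F$, the $\sigma_i$, and primes $p_1,\dots,p_r\notin S\cup S'$. Adding primes that split completely in $L$ does not change $k$.

Let $e$ be a sufficiently large multiple of $6^k\varphi(f)$. We impose three sets of congruences on $(s,t)\in\Z^2$. In each of them $(s,t)\not\equiv(0,0)$ modulo the prime concerned.
\begin{enumerate}[(C1)]
\item For $p\in S$, we require $(s,t)\equiv(p^e,1)\pmod{p^{2e}}$.
\item For $p\in S'$, we require $v_p(\psi_i)=e$ for one form $\psi_i$ whose type is the label of $p$. In case (ii) we are more specific. If $p$ is \'etale, we use the congruence in (C1). If $p$ is toric, we use the form $49z+260t$ and require $1/j(E)\equiv p^e\pmod{p^{e+1}}$. This is possible because $1/j(E)$ is this form times a unit whose class modulo $p$ depends only on $(s,t)$ modulo $p$.
\item For $1\le i\le r$, we require $v_{p_i}(\psi_{i^*})=1$.
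\end{enumerate}

\begin{lem}\label{lem:realise}
Let $\epsilon>0$ be small. If $(s,t)$ satisfies (C1)--(C3) and $0<s<\epsilon t$, then $E$ satisfies (a), (b) and (c) at $\infty$, at the primes in $S\cup S'$, and at the $p_i$, where $p_i$ is labelled by the type of $\psi_{i^*}$.
\end{lem}

\begin{proof}
The types at the primes in $S'$ and at the $p_i$ are correct by the choice of $S$. In case (i), condition (c) is empty. The real place has \'etale type, since $\mu_3$ is not real. For $p\in S$ and $e$ large, $E$ is $p$-adically close to $E^0$, which gives (a) and (b).

Consider case (ii). Multiplicative reduction at a prime $p\equiv1\pmod3$ is split, since otherwise $E(\Q_p)$ would have no point of order $3$. At a toric $p\in S'$, the parameter $u=q$ lies in $p^e(1+p\Z_p)$, so it is a $6^k$-th power.

Now let $p$ satisfy the congruence in (C1). We have $1/n=(s/t)(1+O(s/t))$. Scaling $x$ and $y$ in \eqref{eq:curve} by $n^2$ and $n^3$ gives a model that reduces to $y^2+xy=x^3$. So the reduction is split multiplicative, and by the table it is of \'etale type. Moreover,
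\[u=q_\ell=j(E_\ell)^{-1}\big(1+O(j(E_\ell)^{-1})\big)=(s/t)^{6/\ell}\big(1+O(s/t)\big).\]
Since $s/t\in p^e(1+p^e\Z_p)$, this is a $6^k$-th power for $e$ large.

At the real place, $n$ is large and positive. The cubic in \eqref{eq:two} then has three real roots, of which $0$ is the largest. So $q>0$, and the point of order $2$ lies on the identity component, where it corresponds to $\sqrt q>0$. The point of order $3$ corresponds to $q^{\pm1/3}$. For both $\ell$ the type is \'etale and $u>0$.
\end{proof}

\subsection{Choosing the parameters}

The unconditional main theorem of \cite{FKT} gives an asymptotic formula for linear patterns of primes with prescribed Artin symbols. It extends the work of Green, Tao and Ziegler \cite{GT,GTZ}. We need only the following consequence, in which the hypotheses make every local factor of the formula positive.

\begin{thm}\label{thm:FKT}
Let $F/\Q$ be a finite Galois extension whose maximal abelian subfield lies in $\Q(\zeta_f)$, and let $\sigma_1,\dots,\sigma_r$ lie in the commutator subgroup of $\Gal(F/\Q)$. Let $\Psi_1,\dots,\Psi_r\colon\Z^2\to\Z$ be affine linear forms whose linear parts are pairwise independent and positive on a nonempty open convex cone. Suppose that all values of all $\Psi_i$ are $1$ modulo $f$, and that no prime divides all values of $\prod_i\Psi_i$. Then the cone contains integer points at which the $\Psi_i$ are arbitrarily large distinct primes, with Frobenius conjugate to $\sigma_i$.
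\end{thm}

By the Chinese remainder theorem, (C1)--(C3) hold on a coset $(s_0,t_0)+C\Z^2$, where $C$ is composed of the primes involved. We may assume that $0<s_0<\epsilon t_0$, and that the $\psi_i$ are positive on the cone $0<s<\epsilon t$. For $p\mid C$, the valuation $v_p(\psi_i)$ is constant and non-negative on this coset. Put
\[\kappa_i=\prod_{p\mid C}p^{v_p(\psi_i)},\qquad \Psi_i(s_1,t_1)=\kappa_i^{-1}\,\psi_i(s_0+Cs_1,\ t_0+Ct_1).\]
The $\Psi_i$ take integer values prime to $C$. No prime $p\nmid C$ divides all values of their product, since eleven lines do not cover $\F_p^2$ for $p>13$.

We check that $\Psi_i\equiv1\pmod f$. Let $p^h$ exactly divide $f$, so that $p\in S$. The part of $\kappa_i$ prime to $p$ is a product of $e$-th powers and of primes $p_j\equiv1\pmod f$, so it is $1$ modulo $p^h$. If $\psi_i(0,1)=1$, then $\psi_i(s,t)\equiv1\pmod{p^h}$ by (C1). If $\psi_i=s$, then $s/p^e\equiv1\pmod{p^h}$, again by (C1).

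Theorem \ref{thm:FKT} therefore gives pairs $(s,t)$ as in Lemma \ref{lem:realise} with $\psi_i(s,t)=\kappa_iq_i$, where the $q_i$ are arbitrarily large distinct primes with Frobenius $\sigma_i$ in $F$.

\begin{cor}\label{cor:final}
For such a pair $(s,t)$, the curve \eqref{eq:curve} satisfies $\rank E(L)=\rank E(\Q)>0$.
\end{cor}

\begin{proof}
Add $q_i$ to the configuration with the type of $\psi_i$, and $p_i$ with the type of $\psi_{i^*}$. By Proposition \ref{prop:room}, all $H(X)$ and $H^*(X)$ vanish.

The only bad primes of $E$ not dividing $C$ are the $q_i$. They split completely in $L'$, so the reduction there is split and condition (c) is empty. Together with Lemma \ref{lem:realise}, this shows that $E$ realises the configuration to depth $k$. By Proposition \ref{prop:descent}, \eqref{eq:goal} holds for every $V$, and so $\rank E(L)=\rank E(\Q)$.

Finally, the primes $q_i$ belonging to the numerators of $\xi$ and $\eta$ satisfy the hypothesis of Lemma \ref{lem:rank}. Hence the rank is positive.
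\end{proof}

The denominators of the $j$-invariants of these curves contain arbitrarily large primes. This completes the proof of Theorem \ref{thm:main}.

\begin{rem}\label{rem:parity}
Suppose that all decomposition groups of $L/\Q$ are cyclic, but the Sylow $2$-subgroups of $G$ are not; an example is $L=\Q(\sqrt{13},\sqrt{17})$. Then every place of $\Q$ has an even number of places of $L$ above it. So every elliptic curve over $\Q$ has root number $+1$ over $L$ (cf.\ \cite{DD}). Under the parity conjecture, a curve of stable positive rank in such an extension has rank at least $2$. This is why we use an explicit point rather than an argument from analytic rank one.
\end{rem}

\begin{rem}\label{rem:limits}
In case (ii), solvability provides the subgroup $Z$, and the cyclic decomposition groups allow Lemma \ref{lem:local}(2) to be applied at the ramified primes. In both cases, the condition $\sqrt{-3}\notin L$ provides primes $p\equiv1\pmod3$ with arbitrary Frobenius in $G$, which are needed to balance a configuration. We do not know how to remove these hypotheses.
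\end{rem}

\begin{thebibliography}{ABHS25}

\bibitem[ABHS25]{ABHS} L.~Alp\"oge, M.~Bhargava, W.~Ho and A.~Shnidman. Rank stability in quadratic extensions and Hilbert's tenth problem for the ring of integers of a number field. arXiv:2501.18774.

\bibitem[AK22]{AK} S.~Arias-de-Reyna and J.~K\"onig. Locally cyclic extensions with Galois group $\mathrm{GL}_2(p)$. arXiv preprint, 2022.

\bibitem[BGN93]{BGN} A.~Bremner, R.~K.~Guy and R.~J.~Nowakowski. Which integers are representable as the product of the sum of three integers with the sum of their reciprocals? \emph{Math. Comp.} 61 (1993), 117--130.

\bibitem[DD11]{DD} T.~Dokchitser and V.~Dokchitser. A note on the Mordell--Weil rank modulo $n$. \emph{J. Number Theory} 131 (2011), 1833--1839.

\bibitem[DW00]{DW} H.~Derksen and J.~Weyman. Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients. \emph{J. Amer. Math. Soc.} 13 (2000), 467--479.

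\bibitem[FKT24]{FKT} C.~Frei, J.~K\"onig and M.~Tinkov\'a. Linear constellations in primes with arithmetic restrictions. arXiv:2408.17441.

\bibitem[GT10]{GT} B.~Green and T.~Tao. Linear equations in primes. \emph{Ann. of Math.} 171 (2010), 1753--1850.

\bibitem[GTZ12]{GTZ} B.~Green, T.~Tao and T.~Ziegler. An inverse theorem for the Gowers $U^{s+1}[N]$-norm. \emph{Ann. of Math.} 176 (2012), 1231--1372.

\bibitem[IQS17]{IQS} G.~Ivanyos, Y.~Qiao and K.~V.~Subrahmanyam. Non-commutative Edmonds' problem and matrix semi-invariants. \emph{Comput. Complexity} 26 (2017), 717--763.

\bibitem[Kin94]{King} A.~D.~King. Moduli of representations of finite-dimensional algebras. \emph{Quart. J. Math. Oxford} 45 (1994), 515--530.

\bibitem[KP24]{KP} P.~Koymans and C.~Pagano. Hilbert's tenth problem via additive combinatorics. arXiv:2412.01768.

\bibitem[Lan75]{Langton} S.~G.~Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.} 101 (1975), 88--110.

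\bibitem[MR04]{MR04} B.~Mazur and K.~Rubin. Kolyvagin systems. \emph{Mem. Amer. Math. Soc.} 168 (2004), no.~799.

\bibitem[MR10]{MR10} B.~Mazur and K.~Rubin. Ranks of twists of elliptic curves and Hilbert's tenth problem. \emph{Invent. Math.} 181 (2010), 541--575.

\bibitem[NSW08]{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg. \emph{Cohomology of Number Fields}. Second edition, Springer, 2008.

\bibitem[Poo02]{Poonen} B.~Poonen. Using elliptic curves of rank one towards the undecidability of Hilbert's tenth problem over rings of algebraic integers. In \emph{Algorithmic Number Theory}, Lecture Notes in Comput. Sci. 2369, Springer, 2002, 33--42.

\bibitem[Shl08]{Shl} A.~Shlapentokh. Elliptic curves retaining their rank in finite extensions and Hilbert's tenth problem for rings of algebraic numbers. \emph{Trans. Amer. Math. Soc.} 360 (2008), 3541--3555.

\bibitem[Sil94]{Silverman} J.~H.~Silverman. \emph{Advanced Topics in the Arithmetic of Elliptic Curves}. Springer, 1994.

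\bibitem[Zyw25]{Zywina} D.~Zywina. Rank one elliptic curves and rank stability. arXiv:2505.16960.

\end{thebibliography}

\end{document}
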